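\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}

\title[Effective Mordell for curves with few bad primes]{Effective Mordell for Erd\H{o}s--Selfridge curves and other curves with few bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the effective Mordell conjecture for a new class of curves. Suppose a curve over a number field $K$ has a rational point and its Jacobian has $K$-rational $\ell$-torsion. If the genus is large enough compared with the number of bad places and the $\ell$-rank of the class group, we bound the heights of all $K$-rational points. There is no hypothesis on the Mordell--Weil rank. A superelliptic version shows, for every $K$ and $\ell\geq 2$, that the $K$-points of
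\[ y^\ell=x(x+1)\cdots(x+k-1) \]
have logarithmic height at most $e^{ck}$ once $k$ is large. The proof applies Runge's method in a Golod--Shafarevich tower of covers that depends on the unknown point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and results.}

For integers $k,\ell\geq2$, the Erd\H{o}s--Selfridge curve is
\[ \mathcal C_{k,\ell}: y^\ell=x(x+1)\cdots(x+k-1). \]
Erd\H{o}s and Selfridge \cite{ES} showed that its integer points all have $y=0$, and Sander \cite{San} proposed a description of its rational points. Bennett and Siksek \cite{BS} bounded a prime exponent $\ell$ in terms of $k$ when there is a rational point with $y\neq0$, and Das and Pratt \cite{DP} lowered their bound. Pratt \cite{Pr1,Pr2} treated small exponents. Very recently Xu \cite{Xu} determined $\mathcal C_{k,\ell}(\Q)$ for all $\ell$ and all $k$ beyond an effective constant. He also proved Erd\H{o}s's conjecture that long products of positive terms of a primitive arithmetic progression are not perfect powers.

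These theorems concern the field $\Q$, and they require all or nearly all of the factors to be present. In greater generality one has Faltings's theorem \cite{Fal}, which gives finiteness but no bound for the heights of the points. Finding such a bound is the effective Mordell problem. It is open for general curves, and the known cases are of two kinds. The method of Dem'janenko and Manin \cite{Man,CVV} and that of Garcia-Fritz and Pasten \cite{GP} need a Mordell--Weil rank to be small, as does the method of Chabauty and Coleman \cite{Col}. Methods based on modularity \cite{Alp,FvK} need a suitable family of abelian varieties over the curve, and they restrict the ground field.

We give a method with none of these requirements. It applies in particular to Erd\H{o}s--Selfridge curves over any number field, even when most of the factors are removed. Below, $h$ is the absolute logarithmic Weil height.

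\begin{theorem}\label{thm:ES}
Let $K$ be a number field and $\ell\geq2$ an integer. There are effectively computable constants $k_0$ and $c$, depending only on $K$ and $\ell$, such that for $k\geq k_0$ every $(x,y)\in\mathcal C_{k,\ell}(K)$ satisfies
\[ h(x)\leq e^{ck}. \]
The same bound holds for the $K$-points of $y^\ell=b\prod_{i\in A}(x+i)$, where $A\subseteq\{0,\ldots,k-1\}$ has at least $ck/\log k$ elements and $b\in K^\times$ is a unit at all primes of residue characteristic $\geq k$.
\end{theorem}

The relevant feature of these curves is that they have many more branch points than bad primes. From now on $\ell$ is a prime, and $S$ is a finite set of places of $K$ containing the infinite places and the places above $\ell$. Put
\[ \delta=|S|+\dim_{\F_\ell}\operatorname{Cl}(\mathcal O_{K,S})[\ell]. \]
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $C/K$ be a smooth, projective, geometrically connected curve of genus $g$ with good reduction outside $S$, and let $O\in C(K)$. Suppose that all $\ell$-torsion points of the Jacobian of $C$ are $K$-rational and that
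\[ 2g\geq\delta+3. \]
Then the heights of the points of $C(K)$ are bounded by an effectively computable constant. In particular, $C(K)$ can be computed.
\end{theorem}

For superelliptic curves we prove a version with an explicit bound.

\begin{theorem}\label{thm:line}
Suppose $K$ contains the $\ell$-th roots of unity. Let $\alpha_1,\ldots,\alpha_m$ be $S$-integers whose pairwise differences are $S$-units, and put $H=h(1:\alpha_1:\cdots:\alpha_m)$. Let $x\in K\setminus\{\alpha_1,\ldots,\alpha_m\}$ satisfy
\begin{equation}\label{eq:orb}
\ell\mid\max\{0,\ord_v(x-\alpha_i)\}\qquad\text{for all }v\notin S\text{ and all }i.
\end{equation}
\begin{enumerate}
\item[(a)] If $m>\delta+1+2\sqrt m$, then $h(x)$ is bounded by an effectively computable constant independent of $x$.
\item[(b)] If $m\geq6(\delta+1)$, then, with $E=m[K:\Q]$ and an effective absolute constant $c_0$,
\[ h(x)\leq\exp\big(c_0E(H+\log\ell\cdot\log(E\ell))\big). \]
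\end{enumerate}
\end{theorem}

The hypotheses are mild enough to reach short products over $\Q$.

\begin{corollary}\label{cor:squares}
For every $k\geq9$, the set $\mathcal C_{k,2}(\Q)$ can be computed. For every $k\geq18$, one can compute all integer solutions of
\begin{equation}\label{eq:AP}
n(n+d)\cdots(n+(k-1)d)=y^2,\qquad d\geq1,\quad\gcd(n,d)=1,\quad y\neq0.
\end{equation}
\end{corollary}

Equation \eqref{eq:AP} has no solution with $n>0$ when $4\leq k\leq109$ \cite{ES,HLST}, or when $k$ exceeds an effective constant \cite[Theorem 1.1]{Xu}. Corollary \ref{cor:squares} covers the lengths in between. Thus the question going back to Fermat and Euler, whether a product of four or more consecutive positive terms of a primitive progression can be a square, is reduced to a finite computation.

\begin{remark}
Our bounds are far too large for a computer search. We do not prove effective Mordell for all curves, and the constant $k_0$ in Theorem \ref{thm:ES} depends on $\ell$. The proofs use neither Faltings's theorem nor the Mordell--Weil theorem.
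\end{remark}

\subsection{Notation.}
For a place $v$ of a number field $L$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, the field $\C_v$ is the completed algebraic closure of $L_v$, and $n_v=[L_v:\Q_v]/[L:\Q]$. Thus $h(x)=\sum_vn_v\log^+|x|_v$. We put $(\beta_v,\vartheta_v)=(4,1)$ for infinite $v$ and $(\beta_v,\vartheta_v)=(1,|\ell|_v^2)$ for finite $v$, so that
\[ \sum_vn_v\log\beta_v=\log4,\qquad\sum_vn_v\log(1/\vartheta_v)=2\log\ell. \]
We write $G_L$ for the absolute Galois group of $L$ and $\pi(x)$ for the number of primes up to $x$.

Let $z$ be a nonconstant function on a curve $Y/L$. A \emph{sheet} over an open disc in $\C_v$ is an analytic map $\sigma$ from the disc to $Y(\C_v)$ with $z\circ\sigma=\mathrm{id}$. For finite $v$, analytic means rigid analytic. The sheet \emph{passes through} the points of its image.

\subsection{Outline of the proof and structure of the paper.}
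Let $P$ be a rational point of height $h$, and let $\omega$ be the number of places at which $P$ is close to a fixed point $O$. Since there are few small primes, $\omega\ll h/\log h$. Runge's method \cite{Bom} bounds $h$ when a curve has more than $\omega$ rational points ``at infinity.'' As $\omega$ is unbounded, no single curve has enough of them.

We therefore let the curve depend on $P$. We construct covers of arbitrarily large degree, over one number field, in which both $O$ and $P$ split completely. We then prove a form of Runge's theorem whose constants do not involve the degree or genus of the cover. It gives $h\ll\omega\log\log h$, where the factor $\log\log h$ comes from the places above $\ell$. The two inequalities together bound $h$.

Towers of curves with a split rational point were studied by Frey, Kani and V\"olklein \cite{FKV}. Chenal \cite{Che} and Keller and Pagano \cite{KP} recently used the Golod--Shafarevich inequality to build infinite \'etale towers of arithmetic surfaces. The construction in \cite{KP} also starts from a hyperelliptic curve with few bad primes, and our Proposition \ref{prop:tower} is a result of the same type. Imposing deep relations on a Golod--Shafarevich group is a familiar device; see \cite{Ers,HMR}. Our Runge inequality is proved with an interpolation determinant in the style of Laurent. As far as we know, the use of such towers to bound heights is new.

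Section \ref{sec:red} deduces all our results from Proposition \ref{prop:key}, and Section \ref{sec:prelim} contains two lemmas. Section \ref{sec:red2} reduces Proposition \ref{prop:key} to the existence of the covers and the Runge inequality. These are proved in Sections \ref{sec:tower} and \ref{sec:runge}.

\section{Reduction to a key proposition}\label{sec:red}

We handle two cases together. Each involves a curve $C/K$, a finite set $B\subset C(K)$, and points $O,P\in C(K)\setminus B$.
\begin{enumerate}
\item[(I)] $C=\mathbb P^1$ with coordinate $X$, $B=\{\alpha_1,\ldots,\alpha_m\}$, $O=\infty$ and $P=x$, under the hypotheses of Theorem \ref{thm:line}(a). These hypotheses follow from those of part (b).
\item[(II)] $C$ and $O$ are as in Theorem \ref{thm:main}, $B=\emptyset$, and $P\in C(K)$.
\end{enumerate}
In both cases $K$ contains the $\ell$-th roots of unity; in case (II) this follows from the Weil pairing.

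\begin{proposition}\label{prop:key}
In either case there is an effectively computable integer $q\geq1$, independent of $P$, with the property below. In case (I) with $m\geq6(\delta+1)$ one may take $q=1$.

Let $z\in K(C)$ satisfy $z(O)=0$ and $z_0=z(P)\neq0,\infty$, and put $h=h(z_0)$. For each place $v$ of $K$ let $R_v,R_v'\in(0,1]$, almost all equal to $1$. Suppose there is a sheet through $O$ over $|z|_v<R_v$ and a sheet through $P$ over $|z-z_0|_v<R'_v$, both avoiding $B$. Put $\lambda_v=\log(R_v/|z_0|_v)$ if the first sheet passes through $P$, and $\lambda_v=0$ otherwise. Suppose $a,b\geq1$ and $0<\varepsilon\leq1$ satisfy
\begin{equation}\label{eq:local}
\sum_vn_v\log\frac1{R_v}\leq b,\qquad\sum_vn_v\log\frac1{R'_v}\leq a(h+b),\qquad\sum_vn_v\lambda_v\geq\varepsilon h-b.
\end{equation}
Then, with $E=q[K:\Q]a\varepsilon^{-2}$ and an effective absolute constant $c_1$,
\[ h\leq\exp\big(c_1E(b+\log\ell\cdot\log(E\ell))\big). \]
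\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:line} assuming Proposition \ref{prop:key}]
We may assume $x\neq0$. Take $z=1/X$, so that $h=h(x)$, and put
\[ R_v=\frac1{\max\{1,|\alpha_1|_v,\ldots,|\alpha_m|_v\}},\qquad R'_v=\min\Big\{1,\min_{\alpha_i\neq0}|z_0-1/\alpha_i|_v\Big\}. \]
The corresponding discs avoid $B$. The first sum in \eqref{eq:local} equals $H$. The second is at most
\[ \sum_{\alpha_i\neq0}h(z_0-1/\alpha_i)\leq m(h+H+\log2). \]
Finally $\lambda_v=\log^+(R_v|x|_v)\geq\log^+|x|_v-\log(1/R_v)$, so the third sum is at least $h-H$. Apply Proposition \ref{prop:key} with $a=m$, $b=H+1$ and $\varepsilon=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES}]
It suffices to treat the second equation. Replace $\ell$ by a prime divisor and $K$ by $K(\mu_\ell)$, and assume $k>\ell$. Let $S$ consist of the infinite places and the places of residue characteristic less than $k$. Then $|S|\leq[K:\Q](\pi(k)+1)$, and $\operatorname{Cl}(\mathcal O_{K,S})$ is a quotient of the class group of $K$. Hence $m=6(\delta+1)\ll_{K,\ell}k/\log k$. For suitable $c$ we may therefore choose $m$ elements $i\in A$, and we take the numbers $-i$ as our $\alpha_1,\ldots,\alpha_m$. Then $H\leq\log k$.

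If $y=0$, then $h(x)\leq\log k$. Suppose $y\neq0$. If $v\notin S$ and $\ord_v(x+i)>0$ for some $i\in A$, then $b$ and the other factors are units at $v$, so $\ord_v(x+i)=\ell\ord_v(y)$. Thus \eqref{eq:orb} holds. Theorem \ref{thm:line}(b) gives $h(x)\leq\exp(O_{K,\ell}(m\log k))$, as required.
\end{proof}

For a general curve, the sheets come from the implicit function theorem.

\begin{lemma}\label{lem:implicit}
Let $F\in\C_v[z,u]$ have total degree at most $d$, with $F(0,0)=0$ and $\xi=F_u(0,0)\neq0$. Let $M\geq1$ bound the absolute values of its coefficients. Put $\eta=\min\{1,|\xi|_v\}/M$ for finite $v$, and $\eta=\min\{1,|\xi|_v\}/(2(d+1)^2M)$ for infinite $v$. For $|z|_v<\eta^2$, the equation $F(z,u)=0$ has exactly one root with $|u|_v<\eta$. This root is simple and is analytic in $z$.
\end{lemma}
\begin{proof}
For infinite $v$ we have $|F(z,u)-\xi u|_v\leq(d+1)^2M\eta^2<|\xi u|_v$ on $|u|_v=\eta$, and Rouch\'e's theorem applies. For finite $v$ and $\eta'<\eta$, the map $u\mapsto u-F(z,u)/\xi$ is a contraction of the disc $|u|_v\leq\eta'$, uniformly for $|z|_v\leq\eta\eta'$. Let $\eta'$ tend to $\eta$.
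\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Proposition \ref{prop:key}]
By generic projection, compute a plane model $F(z,u)=0$ of $C$ over $K$ with the following properties: $F$ has total degree $d\geq2$ and is monic of degree $d$ in $u$, the point $O$ maps to $(0,0)$, and $F_u(0,0)\neq0$. Discard the finitely many, computable, points at which $z$ has a pole or $zF_u$ vanishes. Let $P=(z_0,u_0)$ be any other point of $C(K)$, and put $h=h(z_0)$. Implied constants in this proof are effective and depend only on $K$ and $F$. Since $F$ is monic, $h(u_0)\ll h+1$.

Apply Lemma \ref{lem:implicit} to $F(z,u)$ and to $F(z_0+z,u_0+u)$, with $M$ as small as possible. Let $R_v$ and $R_v'$ be the two values of $\eta^2$. Simple roots give smooth points of the plane model, so we obtain sheets on $C$ through $O$ and $P$. The first sum in \eqref{eq:local} is $O(1)$. The coefficients of $F(z_0+z,u_0+u)$ have height $O(h+1)$, so the second sum is $O(h+1)$.

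If $\max\{|z_0|_v,|u_0|_v\}<R_v$, then the sheet through $O$ passes through $P$, by the uniqueness in Lemma \ref{lem:implicit}. Therefore
\begin{align*}
\sum_vn_v\lambda_v&\geq\sum_vn_v\log^+\frac1{\max\{|z_0|_v,|u_0|_v\}}-O(1)\\
&=h(1:z_0:u_0)-h(z_0:u_0)-O(1)\geq h-h(u_0/z_0)-O(1).
\end{align*}
We now use Habegger's effective quasi-equivalence of heights \cite[Theorem 1]{Hab}. If $(x,y)$ is an algebraic zero of an absolutely irreducible polynomial of degree $d_1\geq1$ in $x$ and $d_2\geq1$ in $y$, it states that
\[ |h(x)/d_2-h(y)/d_1|\leq c'\max\{h(x)/d_2,h(y)/d_1\}^{1/2}, \]
with $c'$ explicit in terms of the polynomial. The polynomial $F(z,zy)/z$ is absolutely irreducible, of degree $d-1$ in $z$ and $d$ in $y$. Hence $h(u_0/z_0)\leq(1-1/d)h+O(\sqrt h+1)$.

So \eqref{eq:local} holds with $\varepsilon=1/(2d)$ and with effective constants $a,b$ independent of $P$. Proposition \ref{prop:key} bounds $h(z(P))$, and the points of bounded height can be listed.
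\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:squares}]
Take $K=\Q$, $\ell=2$ and $S=\{\infty\}\cup\{p<k\}$, so that $\delta=\pi(k-1)+1$. Counting integers prime to $6$ gives $\pi(k-1)\leq(k+4)/3$.

The smooth model of $\mathcal C_{k,2}$ has good reduction outside $S$ and rational Weierstrass points, so the $2$-torsion of its Jacobian is rational. For $k\geq11$ we have $2g\geq k-2\geq\delta+3$. For $k=9,10$ we have $2g=8=\delta+3$. Thus Theorem \ref{thm:main} applies.

A solution of \eqref{eq:AP} gives $x=n/d$ satisfying \eqref{eq:orb} for the $m=k$ points $0,-1,\ldots,-(k-1)$. The hypothesis of Theorem \ref{thm:line}(a) holds when $k-5>3\sqrt k$, and hence for $k\geq18$. This bounds $h(x)=\log\max\{|n|,d\}$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

For a finitely generated pro-$\ell$ group $\Pi$, let $I$ be the augmentation ideal of $\F_\ell[[\Pi]]$. The Zassenhaus subgroups are $D_j\Pi=\{\gamma:\gamma-1\in I^j\}$. Here $D_2\Pi$ is the Frattini subgroup, each $D_j\Pi/D_{2j}\Pi$ is elementary abelian, and homomorphisms preserve the filtration. The \emph{depth} of an element of a free pro-$\ell$ group is the largest $j$ for which it lies in $D_j$.

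\begin{lemma}\label{lem:GS}
Suppose $\Pi$ has a pro-$\ell$ presentation with $N$ generators and a set $\mathcal R$ of relators such that
\begin{equation}\label{eq:GS}
1-N\tau+\sum_{\rho\in\mathcal R}\tau^{\operatorname{depth}(\rho)}<0
\end{equation}
for some $0<\tau\leq1/2$. Then $|\Pi/D_j\Pi|\geq2^{j-1}$ for all $j\geq1$.
\end{lemma}
\begin{proof}
Put $a_j=\dim I^j/I^{j+1}$. By Vinberg's form of the Golod--Shafarevich inequality, \eqref{eq:GS} implies that $\sum a_j\tau^j$ diverges \cite[Sections 2.3 and 3.1]{Ers}. Relators of depth one, and infinitely many relators, are allowed there. Since $a_{i+j}\leq a_ia_j$, we get $\inf_ja_j^{1/j}=\lim_ja_j^{1/j}\geq1/\tau\geq2$. Finally, $\F_\ell[\Pi/D_j\Pi]$ surjects onto $\F_\ell[[\Pi]]/I^j$, which has dimension at least $a_{j-1}$.
\end{proof}

We say a finite group $G$ has \emph{length at most $s$} if it has normal subgroups $G=G_0\supseteq\cdots\supseteq G_s=1$ whose successive quotients are elementary abelian $\ell$-groups.

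\begin{lemma}\label{lem:lift}
Let $Y\to C$ be a Galois cover, \'etale outside $B$, whose group $G$ has length at most $s$. Take a sheet on $C$ that avoids $B$, over an open disc of radius $R$ in $\C_v$. Over the concentric open disc of radius $\vartheta_v^sR$, its preimage in $Y$ is a disjoint union of $|G|$ sheets.
\end{lemma}
\begin{proof}
For infinite $v$, use that discs are simply connected. Let $v$ be finite, and center the disc at $0$. By induction along the covers $Y/G_i$, it suffices to treat $s=1$. An elementary abelian cover is a fiber product of $\mathbb Z/\ell$-torsors, so we need only show that such a torsor over $|z|_v<R$ is trivial over $|z|_v<|\ell|_v^2R$.

Let $R_0<R$ lie in $|\C_v^\times|_v$. The ring of analytic functions on $|z|_v\leq R_0$ is a principal ideal domain. By Kummer theory, the torsor is obtained there by extracting an $\ell$-th root of a unit $f=f(0)(1+\sum_{i\geq1}f_iz^i)$, where $|f_i|_vR_0^i<1$. On $|z|_v\leq|\ell|_v^2R_0$ we have
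\[ |f/f(0)-1|_v<|\ell|_v^2\leq|\ell|_v^{\ell/(\ell-1)}, \]
so the binomial series gives an $\ell$-th root of $f$. A section of the torsor is determined by its value at $0$, so these sections glue as $R_0\to R$.
\end{proof}

\section{Reduction of Proposition \ref{prop:key} to Propositions \ref{prop:tower} and \ref{prop:runge}}\label{sec:red2}

The first proposition supplies covers whose degree is doubly exponential in their length.

\begin{proposition}\label{prop:tower}
In case (I) or (II) there are an effectively computable integer $q\geq1$, independent of $P$, and an extension $L/K$ of degree at most $q$, with the following property. For every $s\geq1$ there is a geometrically connected Galois cover $Y\to C_L$, \'etale outside $B$, such that:
\begin{enumerate}
\item its group $G$ has length at most $s$, and $|G|\geq2^{2^s-1}/q$;
\item every point of $Y$ above $O$ or $P$ is $L$-rational.
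\end{enumerate}
In case (I) with $m\geq6(\delta+1)$ one may take $q=1$.
\end{proposition}

In the second proposition, the curve $Y$ affects the conclusion only through the radii.

\begin{proposition}\label{prop:runge}
Let $Y$ be a smooth, projective, geometrically connected curve over a number field $L$, and let $z\in L(Y)$ be nonconstant. Let $O_1,\ldots,O_w\in Y(L)$ be distinct zeros of $z$, and let $Q\in Y(L)$ have $z_0=z(Q)\neq0,\infty$.

For each place $v$ let $0<r_v\leq1/\beta_v$ and $0<r'_v\leq1$, almost all equal to $1$. Suppose there is a sheet through each $O_j$ over $|z|_v<\beta_vr_v$, and a sheet through $Q$ over $|z-z_0|_v<r'_v$. Let $V$ be a set of places such that, for each $v\in V$, we have $|z_0|_v<r_v$ and one of the sheets through the $O_j$ passes through $Q$.

If $t$ is a positive integer with $\deg z\geq wt+1$, then
\[ 2t\sum_{v\in V}n_v\log\frac{r_v}{|z_0|_v}\leq wt^2\sum_vn_v\log\frac1{r_v}+\sum_vn_v\log\frac1{r'_v}+3h(z_0)+3. \]
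\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:key} assuming Propositions \ref{prop:tower} and \ref{prop:runge}]
We may assume $h\geq48E^2$. Take $q$ and $L$ from Proposition \ref{prop:tower}. Places now refer to $L$; they inherit $R_v$, $R_v'$ and $\lambda_v$ from $K$, and \eqref{eq:local} still holds. Put
\[ d_L=[L:\Q],\qquad t=\lceil(a+4)/\varepsilon\rceil. \]
Then $t\leq6a/\varepsilon$, so $d_Lt/\varepsilon\leq6E$ and $h\geq8qd_Lt$.

We first count the places with $|z_0|_v<1$. At most $d_L(\pi(\sqrt h)+1)\leq d_Lh/\log h$ places are infinite or lie above a prime $p\leq\sqrt h$. Every other place with $|z_0|_v<1$ contributes at least $(\log h)/(2d_L)$ to $h=\sum_vn_v\log^+(1/|z_0|_v)$. Hence
\begin{equation}\label{eq:count}
\#\{v:|z_0|_v<1\}\leq3d_Lh/\log h.
\end{equation}

Let $s$ be the least positive integer with $2^{2^s}\geq h^2$, so that $s\ll\log\log h$. Let $Y$ be the corresponding cover, and let $Q\in Y(L)$ lie above $P$. The degree of $z$ on $Y$ is at least
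\begin{equation}\label{eq:degree}
|G|\geq h^2/(2q)\geq4d_Lth.
\end{equation}
Put
\[ r_v=\vartheta_v^sR_v/\beta_v,\qquad r'_v=\vartheta_v^sR'_v,\qquad c=b+2s\log\ell+\log4. \]
By Lemma \ref{lem:lift}, the sheets required in Proposition \ref{prop:runge} exist through $Q$ and through every point above $O$.

Let $V$ be the set of places with $\lambda_v>\log(R_v/r_v)$. For $v\in V$ we have $|z_0|_v<r_v$, and $P$ lies on the sheet through $O$. By Lemma \ref{lem:lift}, $Q$ lies on the sheet through some point above $O$. Let $O_1,\ldots,O_w$ be the distinct points that occur as $v$ runs over $V$. They are $L$-rational. By \eqref{eq:count} we have $w\leq3d_Lh/\log h$, so \eqref{eq:degree} gives $\deg z\geq wt+1$.

From \eqref{eq:local} we obtain
\[ \sum_vn_v\log\frac1{r_v}\leq c,\qquad\sum_vn_v\log\frac1{r'_v}\leq a(h+c), \]
and
\[ \sum_{v\in V}n_v\log\frac{r_v}{|z_0|_v}\geq\sum_vn_v\Big(\lambda_v-\log\frac{R_v}{r_v}\Big)\geq\varepsilon h-c. \]
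Proposition \ref{prop:runge} now yields
\[ 2t(\varepsilon h-c)\leq wt^2c+a(h+c)+3h+3. \]
Since $t\varepsilon\geq a+4$ and $c\geq1$, this implies $t\varepsilon h\leq(w+2)t^2c$. But $w+2\leq4d_Lh/\log h$, so we may cancel $h$ to get
\[ \log h\leq4d_Ltc/\varepsilon\leq24Ec\ll E(b+\log\ell\cdot\log\log h). \]
It follows that $\log h\ll E(b+\log\ell\cdot\log(E\ell))$.
\end{proof}

\section{Proof of Proposition \ref{prop:tower}}\label{sec:tower}

\subsection{The Galois action}

Let $\Omega$ be the maximal pro-$\ell$ Galois extension of $\overline K(C)$ that is unramified outside $B$ and has ramification indices dividing $\ell$. Let $\Theta$ be its Galois group. By Riemann's existence theorem, $\Theta$ has a pro-$\ell$ presentation with generators $x_1,\ldots,x_e$ and $f$ relators, all of depth at least $2$.
\begin{itemize}
\item In case (I) we have $e=m-1$ and $f=m$. The relators are $x_1^\ell,\ldots,x_e^\ell$ and $(x_1\cdots x_e)^\ell$.
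\item In case (II) we have $e=2g$ and $f=1$.
\end{itemize}
In both cases our hypotheses give
\begin{equation}\label{eq:ef}
e>\delta,\qquad(e-\delta)^2>4f.
\end{equation}

The extension $\Omega/K(C)$ is Galois, and its group is an extension of $G_K$ by $\Theta$. Choose places of $\Omega$ above $O$ and $P$. Their decomposition groups define sections $\iota_O$ and $\iota_P$ of this extension. We use $\iota_O$ to write the group as $\Theta\rtimes G_K$, and we define $\kappa:G_K\to\Theta$ by $\iota_P(\gamma)=\kappa(\gamma)\iota_O(\gamma)$.

Let $\Gamma$ be the Galois group of the maximal pro-$\ell$ extension of $K$ unramified outside $S$. By Kummer theory, $\operatorname{Hom}(\Gamma,\F_\ell)$ is an extension of $\operatorname{Cl}(\mathcal O_{K,S})[\ell]$ by $\mathcal O_{K,S}^\times/\mathcal O_{K,S}^{\times\ell}$. The latter group has dimension $|S|$, so $\Gamma$ is generated by $\delta$ elements.

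\begin{lemma}\label{lem:action}
The group $G_K$ acts trivially on $\Theta/D_2\Theta$. Its action on $\Theta$ and the map $\kappa$ both factor through $\Gamma$.
\end{lemma}
\begin{proof}
In case (I), $\Theta/D_2\Theta$ corresponds to the extension generated by $\ell$-th roots of the functions $(X-\alpha_i)/(X-\alpha_m)$. The action on it is trivial because $\mu_\ell\subset K$. In case (II), $\Theta/D_2\Theta$ is the $\ell$-torsion of the Jacobian, on which the action is trivial by hypothesis. The automorphisms of $\Theta$ that are trivial on its Frattini quotient form a pro-$\ell$ group, so $G_K$ acts through a pro-$\ell$ group.

Next we show that any inertia group $I_v$ above a place $v\notin S$ acts trivially and is killed by $\kappa$. This is the Chevalley--Weil argument, as used for ramified covers by Darmon and Granville \cite{DG}. Let $K'$ be the fixed field of $I_v$, and let $R\subset K'$ be the corresponding strictly henselian valuation ring. The curve $C$ extends to a smooth proper curve over $R$, and $B$ extends to disjoint sections. Let $\mathcal U$ be the complement of these sections.

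Since $\ell$ is invertible in $R$, Grothendieck's specialization theorem \cite[Exp.~X and XIII]{SGA} says that $\mathcal U_{\overline K}\to\mathcal U$ induces an isomorphism on maximal pro-$\ell$ quotients of fundamental groups. Hence $\Omega=\overline K\Omega_0$, where $\Omega_0/K'(C)$ is Galois with group $\Theta$, is linearly disjoint from $\overline K$, and is a union of function fields of \'etale covers of $\mathcal U$. Thus
\[ \operatorname{Gal}(\Omega/K'(C))=\Theta\times\mathcal N,\qquad\mathcal N=\operatorname{Gal}(\Omega/\Omega_0). \]

A point of $\mathcal U(R)$ splits completely in $\Omega_0$, because $R$ is strictly henselian. This applies to $O$. It also applies to $P$, unless we are in case (I) and $\ord_v(x-\alpha_i)>0$ for some $i$. In that event we use Abhyankar's lemma \cite[Exp.~XIII, \S5]{SGA}. Over the strict henselization of $\mathbb P^1_R$ at the reduction of $x$, every component of each finite subcover is either trivial or given by an $\ell$-th root of $X-\alpha_i$. By \eqref{eq:orb}, $x-\alpha_i$ is an $\ell$-th power in $K'$. So $P$ splits completely in this event too.

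It follows that $\iota_O(I_v)=\mathcal N=\iota_P(I_v)$. Hence $I_v$ acts trivially on $\Theta$ and $\kappa(I_v)=1$. The action therefore factors through $\Gamma$. The homomorphism $G_K\to\Theta\rtimes\Gamma$ induced by $\iota_P$ has pro-$\ell$ target and kills every such $I_v$, so it also factors through $\Gamma$.
\end{proof}

\subsection{The proof of Proposition \ref{prop:tower}}

Let $\mathcal F$ be the free pro-$\ell$ group on $\gamma_1,\ldots,\gamma_\delta$, and fix a surjection $\mathcal F\to\Gamma$. Put $\Pi=\Theta\rtimes\mathcal F$. By Lemma \ref{lem:action} we have two homomorphisms $\mathcal F\to\Pi$, namely
\[ j_O(\gamma)=\gamma,\qquad j_P(\gamma)=\kappa(\gamma)\gamma. \]
The group $\Pi$ has a presentation on the $e+\delta$ generators $x_i,\gamma_j$. Its relators are the $f$ relators of $\Theta$, together with $e\delta$ relators expressing each $\gamma_jx_i\gamma_j^{-1}$ in terms of $x_1,\ldots,x_e$. The latter have depth at least $2$, since the action on $\Theta/D_2\Theta$ is trivial.

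For an integer $\nu\geq1$, let $\overline\Pi$ be the quotient of $\Pi$ by the closed normal subgroup generated by $j_O(D_\nu\mathcal F)$ and $j_P(D_\nu\mathcal F)$. We choose $\nu$ so that Lemma \ref{lem:GS} applies to $\overline\Pi$.

The space $D_j\mathcal F/D_{j+1}\mathcal F$ has dimension at most $\delta^j$, and lifts of bases of these spaces, for $j\geq\nu$, topologically generate $D_\nu\mathcal F$. As $\mathcal F$ is free, $j_O$ and $j_P$ lift to homomorphisms into the free pro-$\ell$ group on the $x_i,\gamma_j$, and these lifts do not decrease depth. So for $\overline\Pi$ the left side of \eqref{eq:GS} is at most
\begin{equation}\label{eq:series}
1-(e+\delta)\tau+(e\delta+f)\tau^2+2\sum_{j\geq\nu}(\delta\tau)^j.
\end{equation}
Take $\tau=(e+\delta)/(2(e\delta+f))$. Then $\tau\leq1/2$, and $\delta\tau<1$ because $\delta<e$. The first three terms of \eqref{eq:series} sum to
\[ -\frac{(e-\delta)^2-4f}{4(e\delta+f)}, \]
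which is negative by \eqref{eq:ef}. Thus \eqref{eq:series} is negative for some $\nu$ computable from $e$, $f$ and $\delta$.

In case (I) with $m\geq6(\delta+1)$ we can take $\nu=1$. Only the $2\delta$ extra relators $j_O(\gamma_j)$ and $j_P(\gamma_j)$ are then needed, and the left side of \eqref{eq:GS} is at most $1-(e-\delta)\tau+(e\delta+f)\tau^2$. This is negative at $\tau=(e-\delta)/(2(e\delta+f))\leq1/2$, because
\[ (e-\delta)^2\geq\tfrac{25}{36}m^2>4m(\delta+1)\geq4(e\delta+f). \]

Put $q=\ell^{\delta+\delta^2+\cdots+\delta^{\nu-1}}$, so that $[\mathcal F:D_\nu\mathcal F]\leq q$, and $q=1$ when $\nu=1$. Let $L$ be the fixed field of the image of $D_\nu\mathcal F$ in $\Gamma$. Then $[L:K]\leq q$.

Given $s$, let $G$ be the image of $\Theta$ in $\overline\Pi/D_{2^s}\overline\Pi$. This image has index at most $q$, so Lemma \ref{lem:GS} gives $|G|\geq2^{2^s-1}/q$. Intersecting $G$ with the images of the subgroups $D_{2^i}\overline\Pi$, for $0\leq i\leq s$, shows that $G$ has length at most $s$.

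Every element of $G_L$ has the same image in $\Gamma$ as some $\gamma\in D_\nu\mathcal F$. Both $j_O(\gamma)$ and $j_P(\gamma)$ are trivial in $\overline\Pi$. Hence $G_L$ acts trivially on $G$, and $\kappa(G_L)$ has trivial image in $G$. The surjection $\Theta\to G$ therefore extends to a homomorphism
\[ \operatorname{Gal}(\Omega/L(C))=\Theta\rtimes G_L\longrightarrow G \]
that kills both $\iota_O(G_L)$ and $\iota_P(G_L)$. Its kernel defines a Galois cover $Y\to C_L$ with group $G$, \'etale outside $B$. The cover is geometrically connected because $\Theta$ surjects onto $G$. The decomposition groups at $O$ and $P$ are trivial, so all points above them are $L$-rational. \qed

\section{Proof of Proposition \ref{prop:runge}}\label{sec:runge}

Let $U$ be a large integer and put $T=tU$. We will let $U\to\infty$ with everything else fixed. In this section implied constants may depend on all the data except $U$. The existence of the sheets shows that $z$ is a local parameter at each $O_j$, and that $z-z_0$ is a local parameter at $Q$.

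\subsection{A nonzero determinant}

Let $\mathcal D$ be the polar divisor of $z$, let $N=\deg z$, and let $g_Y$ be the genus of $Y$. The divisor $\mathcal E=T(O_1+\cdots+O_w)+UQ$ has degree $(wt+1)U\leq NU$. Hence $(U+2g_Y)\mathcal D-\mathcal E$ has degree at least $2g_Y$. By Riemann--Roch, functions in $H^0(Y,(U+2g_Y)\mathcal D)$ can be given any prescribed first $T$ Taylor coefficients at each $O_j$, together with any prescribed first $U$ Taylor coefficients at $Q$.

Fix a basis $e_1,\ldots,e_N$ over $L[z]$ of the integral closure of $L[z]$ in $L(Y)$, and let $e_1^*,\ldots,e_N^*$ be the dual basis for the trace form. Any $\varphi\in H^0(Y,(U+2g_Y)\mathcal D)$ equals $\sum_i\operatorname{Tr}(\varphi e_i^*)e_i$. The coefficients are polynomials in $z$ of degree at most $U+O(1)$, as one sees from their poles at $z=\infty$.

Form the matrix with one column for each function $\varphi=z^ne_i$, where $0\leq n\leq U+O(1)$, and one row for each of the $(wt+1)U$ Taylor coefficients above. Its entries lie in $L$, and it has full row rank. Let $\Delta\in L^\times$ be a nonzero maximal minor.

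Each $e_i$ satisfies a monic equation over $L[z]$. So there are constants $M$ and $c_v\geq1$, independent of $U$ and with $c_v=1$ for almost all $v$, such that every column function satisfies
\begin{equation}\label{eq:sup}
|\varphi|_v\leq c_v\max\{1,|z|_v\}^{U+M}
\end{equation}
at all points of $Y(\C_v)$ where $z$ is finite.

\subsection{Local estimates}

Write $a_{j,i}(\varphi)$ for the $i$-th Taylor coefficient of $\varphi$ at $O_j$, and $b_u(\varphi)$ for the $u$-th Taylor coefficient at $Q$. Applying \eqref{eq:sup} and Cauchy's inequality on the given sheets, we get for all $i,u\geq0$
\begin{align}
|a_{j,i}(\varphi)|_v&\leq c_v(\beta_vr_v)^{-i}\leq c_vr_v^{-i},\label{eq:rowO}\\
|b_u(\varphi)|_v&\leq c_v\big(\beta_v\max\{1,|z_0|_v\}\big)^{U+M}(r'_v)^{-u}.\label{eq:rowQ}
\end{align}

For $v\in V$ we can do better. Suppose $Q$ lies on the sheet through $O_j$. Re-expanding the power series on that sheet about $z_0$ gives
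\[ b_u(\varphi)=\sum_{i\geq u}\binom iu z_0^{i-u}a_{j,i}(\varphi). \]
The terms with $i<T$ form a linear combination of rows belonging to $O_j$, with coefficients independent of $\varphi$. We subtract this combination from the row of $b_u$, which does not change $\Delta$. The new entries satisfy
\begin{equation}\label{eq:tail}
\Big|\sum_{i\geq T}\binom iu z_0^{i-u}a_{j,i}(\varphi)\Big|_v\leq c_v|z_0|_v^{-u}\Big(\frac{|z_0|_v}{r_v}\Big)^T.
\end{equation}
For finite $v$ this follows from \eqref{eq:rowO} and the ultrametric inequality. For infinite $v$ it follows from the first bound in \eqref{eq:rowO}, since $\beta_v=4$, $\binom iu\leq2^i$ and $\sum_{i\geq T}2^{-i}\leq1$.

We now expand $\Delta$ and multiply the bounds for the rows. For $v\notin V$, \eqref{eq:rowO} and \eqref{eq:rowQ} give
\[ \log|\Delta|_v\leq\frac{wT^2}2\log\frac1{r_v}+\frac{U^2}2\log\frac1{r'_v}+U(U+M)\big(\log\beta_v+\log^+|z_0|_v\big)+\epsilon_v. \]
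For $v\in V$ we have $|z_0|_v<1$, and \eqref{eq:rowO} and \eqref{eq:tail} give
\[ \log|\Delta|_v\leq\frac{wT^2}2\log\frac1{r_v}+\frac{U^2}2\log\frac1{|z_0|_v}-UT\log\frac{r_v}{|z_0|_v}+\epsilon_v. \]
Here $\epsilon_v$ is $(wt+1)U\log c_v$, plus $\log(((wt+1)U)!)$ if $v$ is infinite. Thus $\sum_vn_v\epsilon_v=O(U\log U)$.

Multiply these inequalities by $n_v$ and sum over $v$. The left side is zero by the product formula. Also $\sum_{v\in V}n_v\log(1/|z_0|_v)\leq h(z_0)$. Dividing by $U^2/2$ and letting $U\to\infty$, we obtain
\[ 0\leq wt^2\sum_vn_v\log\frac1{r_v}+\sum_vn_v\log\frac1{r'_v}+3h(z_0)+2\log4-2t\sum_{v\in V}n_v\log\frac{r_v}{|z_0|_v}. \]
Since $2\log4<3$, the proposition follows. \qed

\end{document}
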